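\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\half}{\frac{1}{2}}
\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Nonvanishing of Dirichlet $L$-functions in product sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA$ and $\cB$ be arbitrary sets of Dirichlet characters to a large prime modulus $p$. We show that $L(\frac12,\chi_1\chi_2)\ne0$ for at least $\frac12-o(1)$ of the pairs $(\chi_1,\chi_2)\in\cA\times\cB$ if both sets have $p^{1-o(1)}$ elements, for more than $\frac5{13}$ of the pairs if both have at least $p^{124/125}$ elements, and for an explicit positive proportion whenever $|\cA|^2|\cB|\ge p^{2+\epsilon}$. The best proportion in the literature for prime moduli is $\frac5{13}$, for the family of all primitive characters.
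\end{abstract}

\maketitle

\section{Introduction}

Khan, Mili\'cevi\'c and Ngo \cite{kmn} proved that $L(\half,\chi)\neq0$ for at least $\frac5{13}-\epsilon$ of the primitive characters $\chi$ to a large prime modulus $p$. Their theorem does not say where these characters lie. It allows, for instance, the central value to vanish on a whole subgroup of index $3$. In this paper we raise the proportion to $\half-\epsilon$ and prove it inside every large product set of characters. No structure is required of the two factors, and a positive proportion survives when they are sparse by a considerable power of $p$.

For $0<\eta<\half$, put
\begin{equation}\label{vartheta}
\vartheta(\eta)=\max\Big\{\half-\eta,\ \ \frac58-\frac{5\eta}2,\ \ \max_{j\in\mathbb{Z},\,j\ge2}\Big(1-\frac1j-(4j+2)\eta\Big)\Big\},\qquad
\mathcal{P}(\eta)=\frac{\vartheta(\eta)}{1+\vartheta(\eta)}.
\end{equation}

\begin{theorem}\label{thm:main}
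Let $\epsilon>0$ and $0<\eta<\half$, and let the prime $p$ be sufficiently large in terms of $\epsilon$ and $\eta$. Let $\cA$ and $\cB$ be any sets of Dirichlet characters modulo $p$ with
\[
|\cA||\cB|\ge p^{2-2\eta},\qquad |\cA|^2|\cB|\ge p^{2+\epsilon}.
\]
Then $L(\half,\chi_1\chi_2)\neq0$ for at least $(\mathcal{P}(\eta)-\epsilon)|\cA||\cB|$ of the pairs $(\chi_1,\chi_2)\in\cA\times\cB$. Here
\begin{equation}\label{Pbounds}
\mathcal{P}(\eta)\ge\max\Big\{\half-2\sqrt\eta,\ \frac{1-2\eta}{3-2\eta}\Big\},\qquad\text{and}\qquad \mathcal{P}(\eta)>\frac5{13}\ \text{ for }\ \eta\le\frac1{125}.
\end{equation}
\end{theorem}

The theorem applies to the usual sparse families.

\begin{corollary}\label{cor:families}
Fix $\epsilon>0$ and $0<\eta<\frac13$. Let $\mathcal{F}$ be one of the following sets of characters modulo a sufficiently large prime $p$:
\begin{enumerate}
\item[(a)] a coset of a subgroup;
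\item[(b)] a progression $\{\chi\psi^j:0\le j<J\}$, where $J$ is at most the order of $\psi$;
\item[(c)] a Galois orbit, that is, the set of all characters of a given order.
\end{enumerate}
If $|\mathcal{F}|\ge p^{1-\eta}$, then the central value is nonzero for at least $(\mathcal{P}(\eta)-\epsilon)|\mathcal{F}|$ members of $\mathcal{F}$. In particular, it is nonzero for at least $\half-\epsilon$ of all primitive characters, and for at least $\half-\epsilon$ of the generators of the character group.
\end{corollary}

Taking factors of different sizes, we reach almost all translates of much smaller sets.

\begin{corollary}\label{cor:translates}
For $\epsilon>0$ and $0<\sigma<1$ there is $c>0$ with the following property. If $p$ is sufficiently large and $\cB$ is any set of at least $p^\sigma$ characters modulo $p$, then for all but at most $p^{1-c}$ characters $\chi$ the central value is nonzero for at least $(\frac{\sigma}{2+\sigma}-\epsilon)|\cB|$ members of $\chi\cB$.
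\end{corollary}

For the full family, a positive proportion was first obtained by Balasubramanian and Murty \cite{balmur}. Iwaniec and Sarnak \cite{iwasar} reached $\frac13$, as did Michel and VanderKam \cite{micvan} with a two-piece mollifier, and Bui \cite{bui} reached $34.11\%$. For prime moduli, Khan and Ngo \cite{khango} obtained $\frac38$ before the $\frac5{13}$ of \cite{kmn}. Qin and Wu \cite{qinwu} and Durkan and Pearce-Crump \cite{dpc} have carried these methods over to composite moduli. The proportion $\half$ is the one given by the one-level density under the Generalized Riemann Hypothesis \cite{hugrud}.

Less is known about subfamilies. Galois orbits modulo high powers of a fixed prime were treated in \cite{kmngalois}. For prime moduli, Fouvry, Kowalski and Michel \cite{fkm} considered subgroups of bounded index. Munsch and Shparlinski \cite{munshp} allowed the index to be as large as $p^{1/8-\epsilon}$, with a proportion that may tend to zero. For almost all $p$, they obtained a positive proportion in subgroups of size at least $p^{5/6+\epsilon}$, and the proportion $\frac17-o(1)$ for size $p^{1-o(1)}$. Recently, Khan \cite{khan} studied the first moment over the generators, and Darbar, Kerr, Munsch and Shparlinski \cite{dkms} studied large values over ratio sets of characters.

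The proportion should of course be $1$. Within the mollifier method, the natural goal is Theorem \ref{thm:main} with $\vartheta(\eta)=1-2\eta$ and without the hypothesis on $|\cA|^2|\cB|$. We do not prove this; our value of $\vartheta$ agrees with it only in the limit $\eta\to0$.

{\bf Convention.} In estimates, $\epsilon$ is a positive number that can be taken as small as we like and may change from line to line. Implied constants may depend on $\epsilon$ and on the fixed parameters $\eta,\gamma,\theta_1,\theta_2,j$. They never depend on $p$, $\cA$ or $\cB$, and $o(1)$ refers to $p\to\infty$ with the same uniformity. We write $e(x)=e^{2\pi ix}$, $d(n)$ for the divisor function, $\tau_\chi$ for the Gauss sum and $S(x,y;p)$ for the Kloosterman sum.

\section{New ideas and a proof sketch}\label{background}

Let $\E$ denote the average of a function of $\chi=\chi_1\chi_2$ over $(\chi_1,\chi_2)\in\cA\times\cB$. Let $\E^*$ be the same average with the terms where $\chi$ is principal replaced by zero. For a positive rational $r=a/b$ in lowest terms, define the height $H(r)=ab$, let $\omega(r)$ be the number of primes dividing $ab$, and put $\chi(r)=\chi(a)\overline\chi(b)$. The orthogonality relations are replaced by
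\[
\E\,\chi(r)=w(r):=\widehat\cA(r)\widehat\cB(r),\qquad \widehat\cA(r)=\frac1{|\cA|}\sum_{\chi\in\cA}\chi(r).
\]
If $|\cA||\cB|\ge p^{2-2\eta}$, then
\begin{equation}\label{wbasic}
\max_{\psi}\E\,\mathbf 1_{\chi=\psi}\le p^{\eta-1},\qquad \sum_{\xi\in\F_p^\times}|w(\xi)|\le p^\eta.
\end{equation}
The first bound holds because the larger set has at least $p^{1-\eta}$ elements. The second follows from the Cauchy--Schwarz inequality and Parseval's identity.

For characters with $\chi(-1)=(-1)^\kappa$ we use the mollifier of \cite{micvan} in the unbalanced form of \cite{kmn},
\begin{equation}\label{moll}
M(\chi)=c_1M_{\theta_1}(\chi)+c_2\frac{i^\kappa\overline\tau_\chi}{p^\half}M_{\theta_2}(\overline\chi),\qquad M_\theta(\chi)=\sum_{m\le p^\theta}\frac{y_m\chi(m)}{m^\half},
\end{equation}
with $c_1>0$, $c_2\ge0$ and real $y_m$ depending on $\theta$. Put $X_\theta=L(\half,\chi)M_\theta(\chi)$. By the functional equation, the mollified moments are
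\begin{align}
\label{S1}\mathcal S_1&=\E^*L(\thalf,\chi)M(\chi)=c_1\E^*X_{\theta_1}+c_2\E^*\overline X_{\theta_2},\\
\label{S2}\mathcal S_2&=\E^*|L(\thalf,\chi)M(\chi)|^2=c_1^2\,\E^*|X_{\theta_1}|^2+c_2^2\,\E^*|X_{\theta_2}|^2+2c_1c_2\,{\rm Re}\,\E^*X_{\theta_1}X_{\theta_2}.
\end{align}
There are two difficulties in evaluating them.

The first is that $w(r)$ may be close to $1$ for many fractions of small height. For subgroups, such fractions are counted through their product sets in \cite{bks,munshp}, and the length of the mollifier in \cite{munshp} is limited by the least height that occurs. We bound $\widehat\cA$ on these fractions for an arbitrary set $\cA$ by raising a polynomial to a high power, as in Heath-Brown's estimate for difference sets \cite{hb}. A hypercontractive inequality in the style of Bonami \cite{bonami} makes this uniform down to bounded heights. At height $h$ it loses a factor $(\log p/\log h)^{\omega(r)}$. We recover this factor from the coefficients of $|X_\theta|^2$ by taking the cutoff in $y_m$ from a Gevrey class, rather than piecewise linear.

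The second difficulty is the cross term in \eqref{S2}. It leads to sums
\[
\frac1p\sum_{n,m\le N}\alpha_n\beta_mS(n,\xi\overline m;p),\qquad N\approx p^{\theta_1+\theta_2+2\eta},
\]
with $\xi$ arbitrary. Parseval's identity bounds these by $\|\alpha\|_2\|\beta\|_2$, and we need a power saving for $N$ almost as large as $p$. Dilating $n$ and $m$ by the same integer does not change the kernel. Hence one large singular value produces many, and it suffices to bound the trace of a high power of a suitable operator. Playing multiplicity against a trace in this way goes back to Sarnak and Xue \cite{sarxue}. For the different kernel $S(n,m;p)$, see the recent work of Blomer and Pascadi \cite{blopas}. Pisier's M\"obius inversion argument \cite{pisier} reduces our trace to complete exponential sums attached to distinct points of $\PP^1(\F_p)$, and we prove square-root cancellation in every one of these sums.

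\section{Mollified moments}\label{sect:moments}

In this section and the next, we fix $0<\eta<\half$ and $0<\gamma<\eta/10$, and put $\delta=\gamma/100$. We assume that
\begin{equation}\label{standing}
|\cA||\cB|\ge p^{2-2\eta},\qquad |\cA|^2|\cB|\ge p^{2+\gamma},\qquad \chi(-1)=(-1)^\kappa\ \text{ for all }\chi\in\cA\cB,
\end{equation}
where $\kappa\in\{0,1\}$. The following substitute for orthogonality is proved in Section \ref{sect:heights}.

\begin{proposition}\label{prop:orth}
Let $\lambda(r)\ll p^\epsilon$ be supported on $H(r)\le p^{2-2\eta-\gamma}$, and suppose that
\begin{equation}\label{tame}
\lambda(r)\ll H(r)^{3\delta}\Big(\frac{\log H(r)}{\log p}\Big)^{\omega(r)}+p^{-\gamma}\qquad\text{for }1<H(r)\le p^\gamma.
\end{equation}
Then
\[
\E^*\sum_r\frac{\lambda(r)\chi(r)}{H(r)^\half}=\lambda(1)+o(1).
\]
\end{proposition}

\subsection{The mollifier}

Let
\begin{equation}\label{thetarange}
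4\gamma\le\theta\le\thalf-\eta-2\gamma.
\end{equation}
Take the continuous function that equals $1$ on $[-\gamma,2\gamma]$, vanishes outside $(-1,\theta-\gamma)$ and is linear on the two remaining intervals. Let $f$ be its convolution with the probability density on $(-\gamma,\gamma)$ proportional to $\exp(-(\gamma^2-x^2)^{-1/\delta})$. Then $0\le f\le1$, and
\begin{equation}\label{fprops}
f=1\text{ on }[0,\gamma],\qquad f=0\text{ on }[\theta,\infty),\qquad \int_0^\infty f'(x)^2\,dx\le\frac1{\theta-3\gamma}.
\end{equation}
This density belongs to the Gevrey class of order $1+\delta$, so $\|f^{(n)}\|_\infty\ll C^n(n!)^{1+\delta}$ uniformly in $n$. Here and below $C$ is a constant, not always the same. Write $e^xf(x)=\int_{\mathbb R}\Phi(t)e^{-itx}\,dt$. Integration by parts gives
\begin{equation}\label{gevrey}
\int_{\mathbb R}|\Phi(t)|(1+|t|)^n\,dt\ll C^n(n!)^{1+\delta}\qquad(n\ge0).
\end{equation}
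We choose
\begin{equation}\label{ym}
y_m=\mu(m)f\Big(\frac{\log m}{\log p}\Big)=\mu(m)\int_{\mathbb R}\Phi(t)\,m^{-(1+it)/\log p}\,dt.
\end{equation}
The integral representation is the one used for smooth sieve weights in \cite[Appendix D]{gretao}. Note that $y_m=\mu(m)$ for $m\le p^\gamma$.

\subsection{Mollified first moment}

For nonprincipal $\chi$, the P\'olya--Vinogradov inequality and the bound $M_\theta(\chi)\ll p^{\theta/2}$ give
\[
X_\theta=M_\theta(\chi)\sum_{n\le p^{1+\theta+\gamma}}\frac{\chi(n)}{n^\half}+o(1).
\]
The product is a Dirichlet polynomial $\sum\lambda(n)\chi(n)n^{-1/2}$ of length at most $p^{2-2\eta-3\gamma}$. We have $|\lambda(n)|\le d(n)$, $\lambda(1)=1$, and $\lambda(n)=0$ for $1<n\le p^\gamma$. Proposition \ref{prop:orth} yields
\begin{equation}\label{first}
\E^*X_\theta=1+o(1).
\end{equation}

\subsection{Mollified second moment}

We start with the square terms in \eqref{S2}. Let
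\[
V(x)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(\frac s2+\frac14+\frac\kappa2)^2}{\Gamma(\frac14+\frac\kappa2)^2}(\pi x)^{-s}\frac{ds}s,\qquad U(x)=2\sum_{n\ge1}\frac{V(n^2x)}n.
\]
Both functions decay faster than any power as $x\to\infty$. Moving the contour to ${\rm Re}\,s=-\frac14$ gives $V(x)=1+O(x^{1/4})$ and $U(x)=\log(C_\kappa/x)+O(x^{1/4})$ for a constant $C_\kappa>0$. Apply the approximate functional equation \cite[Theorem 5.3]{iwakow} to $L(s,\chi)L(s,\overline\chi)$ and extract the greatest common divisor of the two variables. For nonprincipal $\chi$ we get
\[
|L(\thalf,\chi)|^2=\sum_{H(r)\le p^{1+\gamma}}\frac{\chi(r)}{H(r)^\half}U\Big(\frac{H(r)}p\Big)+O(p^{-10}).
\]
Hence $|X_\theta|^2=\sum_r\lambda(r)\chi(r)H(r)^{-1/2}+o(1)$, where
\begin{equation}\label{lambda}
\lambda(r)=H(r)^\half\sum_{\substack{m_1,m_2\\ H'\le p^{1+\gamma}}}\frac{y_{m_1}y_{m_2}}{(m_1m_2H')^\half}U\Big(\frac{H'}p\Big),\qquad H'=H\Big(\frac{rm_2}{m_1}\Big).
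\end{equation}

\begin{lemma}\label{lem:lambda}
The coefficients \eqref{lambda} satisfy the hypotheses of Proposition \ref{prop:orth}, and $\lambda(1)=1+\int_0^\infty f'(x)^2\,dx+o(1)$.
\end{lemma}

\begin{proof}
The support lies in $H(r)\le p^{1+\gamma+2\theta}\le p^{2-2\eta-3\gamma}$. Write $r=a/b$ and $rm_2/m_1=n_1/n_2$ in lowest terms. Then $n_1m_1=ga$ and $n_2m_2=gb$ for an integer $g$, and $H(r)/(m_1m_2H')=g^{-2}$. Each $g$ arises $O(p^\epsilon)$ times, so $\lambda(r)\ll p^\epsilon$.

Now let $H(r)\le p^\gamma$. Then $H'\le p^{1-2\eta}$ whenever $y_{m_1}y_{m_2}\ne0$. By the same count, we may replace $U(H'/p)$ by $\log(C_\kappa p/H')$ at a cost of $O(p^{\epsilon-\eta/2})$. Insert \eqref{ym} and put $z_i=(1+it_i)/\log p$. This gives
\begin{equation}\label{lambdaint}
\lambda(r)=\iint_{\mathbb R^2}\Phi(t_1)\Phi(t_2)\,\frac1{2\pi i}\oint_{|s|=\frac1{2\log p}}Z_r\,(C_\kappa p)^s\frac{ds}{s^2}\,dt_1\,dt_2+O(p^{-\gamma}),
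\end{equation}
with the absolutely convergent series
\begin{align*}
Z_r&=H(r)^\half\sum_{m_1,m_2\ge1}\frac{\mu(m_1)\mu(m_2)}{m_1^{1/2+z_1}m_2^{1/2+z_2}H(rm_2/m_1)^{1/2+s}}\\
&=(ab)^{-s}\prod_{\ell\nmid ab}\big(1-\ell^{-1-z_1-s}-\ell^{-1-z_2-s}+\ell^{-1-z_1-z_2}\big)\\
&\qquad\times\prod_{\ell\mid a}(1-\ell^{s-z_1})(1-\ell^{-1-s-z_2})\prod_{\ell\mid b}(1-\ell^{s-z_2})(1-\ell^{-1-s-z_1}),
\end{align*}
the products being over primes. The first product is $O(C^{\omega(r)})$ times
\begin{equation}\label{zetas}
\frac{\zeta(1+z_1+z_2)}{\zeta(1+z_1+s)\zeta(1+z_2+s)}\ll\frac{(1+|t_1|)(1+|t_2|)}{\log p}.
\end{equation}
Here we used that $1/\zeta(1+z)\ll|z|$ for ${\rm Re}\,z>0$. Moreover $1-\ell^{s-z_i}\ll(1+|t_i|)\log\ell/\log p$. By \eqref{gevrey}, the integral in \eqref{lambdaint} is therefore
\[
\ll C^{\omega}(\omega!)^{1+\delta}\prod_{\ell\mid ab}\frac{\log\ell}{\log p},\qquad\omega=\omega(r).
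\]
Since $\omega!\prod_{\ell\mid ab}\log\ell\le(\log ab)^\omega$, $\omega!\le ab$ and $C^\omega\ll(ab)^\delta$, this proves \eqref{tame}.

Finally, let $r=1$, and put $\nu_i=1+it_i$ and $s=\nu/\log p$. For fixed $t_1,t_2$, the quotient of $Z_1$ by the left side of \eqref{zetas} tends to $1$. By dominated convergence, $\lambda(1)$ tends to
\[
\iint\Phi(t_1)\Phi(t_2)\mathop{\rm Res}_{\nu=0}\frac{e^\nu(\nu_1+\nu)(\nu_2+\nu)}{\nu^2(\nu_1+\nu_2)}\,dt_1\,dt_2
=\iint\Phi(t_1)\Phi(t_2)\Big(1+\frac{\nu_1\nu_2}{\nu_1+\nu_2}\Big)dt_1\,dt_2.
\]
Writing $(\nu_1+\nu_2)^{-1}=\int_0^\infty e^{-(\nu_1+\nu_2)x}dx$, we see that this equals $f(0)^2+\int_0^\infty f'(x)^2dx$.
\end{proof}

From Lemma \ref{lem:lambda}, Proposition \ref{prop:orth} and \eqref{fprops}, we conclude that
\begin{equation}\label{second}
\E^*|X_\theta|^2\le1+\frac1{\theta-3\gamma}+o(1).
\end{equation}

We turn to the cross term. Let $\theta_1,\theta_2$ satisfy \eqref{thetarange} and one of the conditions
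\begin{align}
\label{condI}&\theta_1+\theta_2\le1-\frac1j-(4j+2)\eta-4\gamma\quad\text{for some integer }j\ge2,\\
\label{condII}&\theta_2\le\frac14\quad\text{and}\quad2\theta_1+\theta_2\le1-5\eta-4\gamma.
\end{align}
Put $N=p^{\theta_1+\theta_2+2\eta+3\gamma}$. In both cases $N<p$. For nonprincipal $\chi$, the unbalanced approximate functional equation for $L(s,\chi)^2$ gives
\begin{equation}\label{afe2}
L(\thalf,\chi)^2=\sum_{n\le p^{2+2\gamma}/N}\frac{d(n)\chi(n)}{n^\half}V\Big(\frac{nN}{p^{2+\gamma}}\Big)+\frac{\tau_\chi^2}p\sum_{n\le N}\alpha_n\overline\chi(n)+O(p^{-10}),
\end{equation}
where $\alpha_n=(-1)^\kappa d(n)n^{-1/2}V(np^\gamma/N)$. Multiply by $M_{\theta_1}(\chi)M_{\theta_2}(\chi)=\sum_{m\le N}\beta_m\chi(m)$.

The first sum becomes a Dirichlet polynomial of length at most $p^{2-2\eta-\gamma}$. For $n\le p^\gamma$ its coefficient is $\lambda(n)=(d*\mu*\mu)(n)+O(p^{\epsilon-1/4})$, and $d*\mu*\mu$ is the indicator function of $n=1$. By Proposition \ref{prop:orth}, its average is $1+o(1)$.

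The second sum becomes an expression of size $O(p^\epsilon)$ at the principal character, which we may therefore restore by \eqref{wbasic}. Opening the Gauss sums, we find that $\E^*X_{\theta_1}X_{\theta_2}=1+\mathcal R+o(1)$, where
\begin{equation}\label{R}
\mathcal R=\frac1p\sum_{\xi\in\F_p^\times}w(\xi)\sum_{n,m\le N}\alpha_n\beta_mS(n,\xi\overline m;p).
\end{equation}
Corollary \ref{cor:R} below shows that $\mathcal R=o(1)$. Thus
\begin{equation}\label{cross}
\E^*X_{\theta_1}X_{\theta_2}=1+o(1).
\end{equation}

\subsection{Nonvanishing proportion}

\begin{lemma}\label{lem:prop}
Assume \eqref{standing}, and let $\theta_1,\theta_2$ satisfy \eqref{thetarange}. If $c_2>0$, assume also \eqref{condI} or \eqref{condII}. Then the proportion of pairs in $\cA\times\cB$ with $L(\half,\chi_1\chi_2)\neq0$ is at least
\[
\Big(1+\frac1{(c_1+c_2)^2}\Big(\frac{c_1^2}{\theta_1-3\gamma}+\frac{c_2^2}{\theta_2-3\gamma}\Big)\Big)^{-1}-o(1).
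\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the proportion is at least $|\mathcal S_1|^2/\mathcal S_2$. Substitute \eqref{first}, \eqref{second} and \eqref{cross} into \eqref{S1} and \eqref{S2}.
\end{proof}

\section{Error terms}\label{sect:error}

It remains to prove Proposition \ref{prop:orth} and to bound $\mathcal R$.

\subsection{Fractions of small height}\label{sect:heights}

For $r=\prod\ell^{v_\ell}$ and a point $z=(z_\ell)$ of the product of unit circles indexed by the primes, write $z^r=\prod z_\ell^{v_\ell}$. Norms of functions of $z$ are taken with respect to the Haar probability measure.

\begin{lemma}\label{lem:hyper}
Let $k\ge1$ be an integer, and put $K(r)=\prod_{v_\ell\ne0}7kv_\ell^2$. Every finite sum $G(z)=\sum_rg_rz^r$ satisfies $\|G\|_{2k}^2\le\sum_rK(r)|g_r|^2$.
\end{lemma}

\begin{proof}
First let $G(z)=\sum_vg_vz^v$ be a function of one variable. Put $x=|g_0|$ and $y=\sum_{v\ne0}|g_v|$. Then $|G|^2\le x^2+y^2+Y$, where $Y=2\,{\rm Re}(\overline g_0(G-g_0))$ has mean zero and $|Y|\le2xy$. By convexity, and since $\binom{2k}{2i}\le\binom ki(2k-1)^i$,
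\[
\|G\|_{2k}^{2k}\le\thalf\big((x+y)^{2k}+(x-y)^{2k}\big)\le\big(x^2+(2k-1)y^2\big)^k.
\]
As $y^2\le\frac{\pi^2}3\sum v^2|g_v|^2$, the one-variable case follows.

In general, write $G=\sum_vG_vz_\ell^v$, where $G_v$ depends on the other variables. The one-variable case and the triangle inequality in $L^k$ give
\[
\|G\|_{2k}^2\le\Big\|\sum_vK(\ell^v)|G_v|^2\Big\|_k\le\sum_vK(\ell^v)\|G_v\|_{2k}^2.
\]
We conclude by induction on the number of variables.
\end{proof}

\begin{lemma}\label{lem:spectrum}
Let $\cA$ be any nonempty set of characters modulo $p$. Uniformly for $h\ge2$ and integers $k\ge1$, we have
\[
\sum_{H(r)\le h}|\widehat\cA(r)|^2k^{-\omega(r)}\ll h^\epsilon\Big(\frac{p+h^k}{|\cA|}\Big)^{1/k}.
\]
\end{lemma}

\begin{proof}
A nonzero residue class modulo $p$ contains $O((1+Y/p)\log Y)$ fractions of height at most $Y$, for $Y\ge2$. To see this, order by slope the corresponding primitive points $(a,b)$ in a box $[0,Y_1]\times[0,Y_2]$. Consecutive points span with the origin nonoverlapping triangles of area at least $p/2$, so there are at most $1+2Y_1Y_2/p$ points. Moreover, $O(\log Y)$ boxes of area $2Y$ cover all the points with $ab\le Y$.

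Let $G(z)=\sum_{H(r)\le h}\overline{\widehat\cA(r)}K(r)^{-1}z^r$, and let $G(\chi)$ be the same sum with $\chi(r)$ in place of $z^r$. Put $\Sigma=\sum_{H(r)\le h}|\widehat\cA(r)|^2/K(r)$. Then $\Sigma$ is the mean of $G(\chi)$ over $\cA$, and $\|G\|_{2k}^2\le\Sigma$ by Lemma \ref{lem:hyper}. The polynomial $G^k$ is supported on heights at most $h^k$. By H\"older's inequality, orthogonality and the count above,
\[
\Sigma^{2k}\le\frac1{|\cA|}\sum_{\chi\bmod p}|G(\chi)^k|^2\ll\frac{(p+h^k)\,k\log h}{|\cA|}\,\|G^k\|_2^2\le\frac{(p+h^k)\,k\log h}{|\cA|}\,\Sigma^k,
\]
with an absolute implied constant. The lemma follows because $K(r)\ll H(r)^\epsilon k^{\omega(r)}$.
\end{proof}

\begin{lemma}\label{lem:w}
Assume \eqref{standing}. For $2\le h\le p^{2-2\eta-\gamma}$, we have
\begin{equation}\label{wsum}
\sum_{H(r)\le h}|w(r)|\min\Big(1,\frac{\log h}{\log p}\Big)^{\omega(r)}\ll h^{\half-\frac\gamma5}.
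\end{equation}
Moreover,
\begin{equation}\label{wsum2}
\sum_{H(r)\le p^{2-2\eta-\gamma}}\frac{|w(r)|}{H(r)^\half}\ll p^\epsilon.
\end{equation}
\end{lemma}

\begin{proof}
We use the Cauchy--Schwarz inequality and apply Lemma \ref{lem:spectrum} to $\cA$ and to $\cB$. If $h\ge p$, take $k=1$ for both sets. The square of the sum in \eqref{wsum} is then
\[
\ll\frac{h^{2+\epsilon}}{|\cA||\cB|}\le h^{1+\epsilon}p^{-\gamma}\le h^{1-\frac\gamma2+\epsilon}.
\]
If $h<p$, choose $k$ with $h^k\le p<h^{k+1}$, so that $\log h/\log p\le1/k\le2/(k+1)$. Take $k$ for $\cA$ and $k+1$ for $\cB$. Since $2^{\omega(r)}\ll h^\epsilon$, the square of the sum is
\[
\ll h^\epsilon\Big(\frac p{|\cA|}\Big)^{\frac1k}\Big(\frac{h^{k+1}}{|\cB|}\Big)^{\frac1{k+1}}\le h^{1+\epsilon}\Big(\frac{p^2}{|\cA|^2|\cB|}\Big)^{\frac1{k+1}}\le h^{1+\epsilon}p^{-\frac\gamma{2k}}\le h^{1-\frac\gamma2+\epsilon}.
\]
This proves \eqref{wsum}. In \eqref{wsum2}, bound the terms with $H(r)\le p^\epsilon$ trivially. For the others, use \eqref{wsum} dyadically together with $\epsilon^{-\omega(r)}\ll H(r)^\delta$.
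\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orth}]
At the principal character the sum is $O(p^{1-\eta-\gamma/2+\epsilon})$. By \eqref{wbasic}, we may therefore replace $\E^*$ by $\E$. We must show that
\[
\sum_{r\ne1}\frac{|\lambda(r)w(r)|}{H(r)^\half}=o(1).
\]
The term $p^{-\gamma}$ in \eqref{tame} contributes $O(p^{-\gamma/2}\log p)$. Apart from this term, we have
\[
\lambda(r)\ll H(r)^{3\delta}\min\Big(1,\frac{\log H(r)}{\log p}\Big)^{\omega(r)}
\]
for every $r\neq1$, because $p^\epsilon\gamma^{-\omega(r)}\ll H(r)^{3\delta}$ when $H(r)>p^\gamma$. By \eqref{wsum} and a dyadic subdivision, the terms with $H(r)>H_0$ contribute $O(H_0^{3\delta-\gamma/5})$. Those with $1<H(r)\le H_0$ contribute $O_{H_0}(1/\log p)$. Now let $p\to\infty$ and then $H_0\to\infty$.
\end{proof}

\subsection{A trace estimate}

Let $q$ be a power of $p$, and put $\psi_q(x)=e(\Tr_{\F_q/\F_p}(x)/p)$. For $t\in\F_p$, the map $\phi_t(u)=1/(u-t)$ is a bijection from $\PP^1(\F_q)\setminus\{t\}$ to $\F_q$. For $y\in\F_q^\times$, define $e_{t,y}\in\ell^2(\PP^1(\F_q))$ by
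\[
e_{t,y}(u)=q^{-\half}\psi_q(y\phi_t(u))\quad(u\ne t),\qquad e_{t,y}(t)=0.
\]
For fixed $t$ these vectors are orthonormal. Let $\Pi_{t,y}$ be the orthogonal projection onto $e_{t,y}$, and put
\[
W_{t,s}=\sum_{y\in\F_q^\times}\psi_q(s/y)\,\Pi_{t,y}\qquad(s\in\F_q).
\]

\begin{lemma}\label{lem:trace}
Let $q=p$ and $k\ge2$. If $t_1,\dots,t_k\in\F_p$ are distinct and $s_1,\dots,s_k\in\F_p^\times$, then
\[
\Tr(W_{t_1,s_1}\cdots W_{t_k,s_k})\ll_k1.
\]
\end{lemma}

\begin{proof}
Fix the $t_i$, read indices modulo $k$, and let $T_q(\mathbf s)$ denote this trace over $\F_q$. We first bound $T_q$ in mean square. We then show that it comes from lisse sheaves on all of $\Gm^k$, and deduce the pointwise bound.

\emph{Step 1: the mean square.} For $t\ne t'$, the substitution $x=(u-t')/(u-t)$ identifies $\PP^1\setminus\{t,t'\}$ with $\Gm$, and
\begin{equation}\label{subst}
\phi_t(u)=\frac{x-1}{t-t'},\qquad\phi_{t'}(u)=\frac{x^{-1}-1}{t'-t}.
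\end{equation}
Weil's bound for Kloosterman sums therefore gives $|\langle e_{t,y},e_{t',y'}\rangle|\le2q^{-1/2}$. By Parseval's identity,
\begin{equation}\label{meansq}
\sum_{\mathbf s\in\F_q^k}|T_q(\mathbf s)|^2=q^k\sum_{y_1,\dots,y_k\in\F_q^\times}\prod_i|\langle e_{t_i,y_i},e_{t_{i+1},y_{i+1}}\rangle|^2\le4^kq^k.
\end{equation}

\emph{Step 2: local acyclicity.} Write $S_q(z)=\sum_{y\in\F_q^\times}\psi_q(y+z/y)$. For $\mathbf s\in(\F_q^\times)^k$, computing the trace from the matrix entries gives
\begin{equation}\label{Tsum}
q^kT_q(\mathbf s)=\sum_{\mathbf u\in\mathcal U(\F_q)}\prod_iS_q(g_i),\qquad g_i=s_i\big(\phi_{t_i}(u_i)-\phi_{t_i}(u_{i+1})\big).
\end{equation}
Here $\mathcal U\subset(\PP^1)^k$ is defined by $u_i\ne t_i$ and $u_{i+1}\ne t_i$ for all $i$.

We use $l$-adic sheaves for a prime $l\ne p$. Let $\mathcal K$ be the Kloosterman sheaf on the affine line, with stalks $H^1_c(\Gm,\mathcal L_\psi(y+z/y))$ and trace function $-S_q(z)$. It is lisse on $\Gm$, and its local monodromy at $0$ is unipotent \cite[Sommes trig., 7.8]{sga}. On $(\PP^1)^k\times\Gm^k$, let $\mathcal G_i$ be the extension by zero of $g_i^*\mathcal K$ from the open set $u_i,u_{i+1}\neq t_i$, and let $\mathcal G=\bigotimes_i\mathcal G_i$. We claim that $\mathcal G$ is locally acyclic for the projection $\pi$ to $\Gm^k$.

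Fix a geometric point $(\mathbf u^0,\mathbf s^0)$. Call an index $i$ \emph{polar} if $u_i^0=t_i$ or $u_{i+1}^0=t_i$. For polar $i$, put $b_i=0$ if both equalities hold. Otherwise put $b_i=\phi_{t_i}(u_{i'})$, where $i'\in\{i,i+1\}$ is the index with $u^0_{i'}\neq t_i$. In either case $b_i$ is a regular function near our point. For each $n$, define
\[
x_n=\frac1{s_i(\phi_{t_i}(u_n)-b_i)}=\frac{u_n-t_i}{s_i(1-b_i(u_n-t_i))}\qquad\text{if $u_n^0=t_i$ with $i$ polar},
\]
and $x_n=u_n$ if there is no such $i$. This is unambiguous because the $t_i$ are distinct. The Jacobian of $\mathbf u\mapsto\mathbf x$ at our point is diagonal and invertible. Hence $(\mathbf u,\mathbf s)\mapsto(\mathbf x,\mathbf s)$ is an \'etale map from a neighbourhood of the point to $(\PP^1)^k\times\Gm^k$. On the strict henselization at the point, the factors $\mathcal G_i$ are of three kinds.
\begin{itemize}
\item If $i$ is polar, then $g_i$ equals $1/x_i$, $-1/x_{i+1}$ or $1/x_i-1/x_{i+1}$, and we extend by zero across the zero loci of the coordinates that occur. So $\mathcal G_i$ is pulled back from the $\mathbf x$-space.
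\item If $i$ is not polar and $u_i^0\ne u_{i+1}^0$, then $g_i$ is a unit, and $\mathcal G_i$ is constant.
\item If $i$ is not polar and $u_i^0=u_{i+1}^0$, then $u_i$ and $u_{i+1}$ have undergone the same fractional linear substitution. So $g_i$ is regular, with zero locus $\{x_i=x_{i+1}\}$. By unipotence, $\mathcal G_i$ is a successive extension of constant sheaves on this locus and on its complement, extended by zero.
\end{itemize}
Thus $\mathcal G$ is locally a successive extension of sheaves pulled back from the $\mathbf x$-space. These are locally acyclic over $\Gm^k$, since every constructible sheaf on a variety over a field is universally locally acyclic over that field \cite[Th.\ finitude, 2.16]{sga}. (As usual, the argument is applied to the finite quotients of a lattice.) This proves the claim. Since $\pi$ is proper, all the sheaves $R^n\pi_*\mathcal G$ are lisse on $\Gm^k$ \cite[Th.\ finitude, Appendice]{sga}.

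\emph{Step 3: weights.} The sheaves $R^n\pi_*\mathcal G$ are mixed \cite[3.3.1]{weil2}. By \eqref{Tsum} and the trace formula, there are nonzero integers $n_a$ and pairwise nonisomorphic irreducible lisse sheaves $\mathcal V_a$ on $\Gm^k$ over $\F_p$, each of them pure, such that
\[
q^kT_q(\mathbf s)=\sum_an_a\Tr({\rm Frob}_{\mathbf s,q}\mid\mathcal V_a)\qquad\text{for all $q$ and all }\mathbf s\in(\F_q^\times)^k.
\]
Up to a shift in degree, the stalks of the $R^n\pi_*\mathcal G$ are the compactly supported cohomology groups of $\mathcal L_\psi(\sum_i(y_i+g_i/y_i))$ on $\mathcal U\times\Gm^k$. By \eqref{subst}, this variety is $\Gm^{2k}$ and the phase is a Laurent polynomial of bounded degree. The sum of the Betti numbers of an exponential sum is bounded in terms of the numbers of variables and equations and their degrees \cite[Theorem 12]{katz}. Hence $\sum_a|n_a|\,{\rm rank}\,\mathcal V_a\ll_k1$.

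We may assume that some $\mathcal V_a$ occurs. Let $w_0$ be the largest of their weights. By the Riemann Hypothesis \cite[3.3.1]{weil2}, as $q\to\infty$ through powers of the fixed prime $p$,
\[
q^{-k-w_0}\sum_{\mathbf s\in(\F_q^\times)^k}|q^kT_q(\mathbf s)|^2=\sum_{a,a'}n_an_{a'}\Tr({\rm Frob}_q\mid E_{a,a'})+o(1).
\]
Here $a,a'$ run over the indices of weight $w_0$, and $E_{a,a'}$ is the space of geometric coinvariants of the semisimple sheaf $\mathcal V_a\otimes\mathcal V_{a'}^\vee$. The eigenvalues of ${\rm Frob}_p$ on $E_{a,a'}$ have modulus $1$. By Schur's lemma, the eigenvalue $1$ occurs once if $a=a'$ and does not occur otherwise. So the Ces\`aro mean of the right side over $q=p,p^2,\dots$ tends to $\sum n_a^2\ge1$. By \eqref{meansq}, the left side is at most $4^kq^{2k-w_0}$. Hence $w_0\le2k$, and
\[
|T_p(\mathbf s)|\le\sum_a|n_a|\,{\rm rank}\,\mathcal V_a\ll_k1.\qedhere
\]
\end{proof}

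\subsection{Bilinear forms with Kloosterman sums}

\begin{lemma}\label{lem:bilinear}
Let $j\ge2$ be an integer, $1\le N\le p^{1-1/j}$ and $\xi\in\F_p^\times$. For any complex numbers $\alpha_n$, we have
\[
\sum_{m\le N}\Big|\frac1p\sum_{n\le N}\alpha_nS(n,\xi\overline m;p)\Big|^2\ll p^\epsilon\Big(\frac N{p^{1-1/j}}\Big)^{\frac1{2j}}\sum_{n\le N}|\alpha_n|^2.
\]
\end{lemma}

\begin{proof}
We may assume that $N$ is an integer and $\sum|\alpha_n|^2=1$. Put $k=2j$, $P=\lfloor p^{1-1/j}\rfloor$, $\rho=P/p$ and $D=\lfloor P/N\rfloor$. Let $I=\{1,\dots,P\}\subset\F_p$, and write $\mathbf 1_I(n)=\sum_{t\in\F_p}\hat I(t)e(-nt/p)$. Then
\[
\hat I(0)=\rho,\qquad\sum_t|\hat I(t)|^2=\rho,\qquad\sum_t|\hat I(t)|\ll\log p.
\]
On $\ell^2(\PP^1(\F_p))$, define the self-adjoint operators
\[
B_t=\sum_{m\in\F_p^\times}(\mathbf 1_I(m)-\rho)\,\Pi_{t,\xi\overline m}=\sum_{s\ne0}\hat I(s)W_{t,-s\xi},\qquad\Omega=\sum_{t\in\F_p}|\hat I(t)|B_t.
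\]
Each $B_t$ has operator norm at most $1$. We claim that the Schatten norm $\|\Omega\|_k=(\Tr\Omega^k)^{1/k}$ satisfies
\begin{equation}\label{schatten}
\|\Omega\|_k\ll(\log p)^2.
\end{equation}

Following \cite{pisier}, consider the sum of $\prod_i|\hat I(t_i)|\cdot\Tr(B_{t_1}\cdots B_{t_k})$ over distinct $t_1,\dots,t_k$. It is $O((\log p)^{2k})$ by Lemma \ref{lem:trace}. For a partition $\varpi$ of $\{1,\dots,k\}$, let $\Sigma_\varpi$ be the sum of the same terms over all tuples that are constant on each block of $\varpi$. By M\"obius inversion, the sum over distinct tuples is a linear combination of the $\Sigma_\varpi$, with coefficients depending only on $\varpi$. The partition into singletons has coefficient $1$ and contributes $\Tr\Omega^k$.

Any other $\varpi$ has $i\le k-2$ singletons, and summing over these produces $i$ factors $\Omega$. By H\"older's inequality for Schatten norms, the resulting trace is at most $\|\Omega\|_k^i(p+1)^{1-i/k}$ in absolute value. Each block of size $b\ge2$ contributes a factor $\sum_t|\hat I(t)|^b\le\rho^{b/2}$. Since $\rho\le p^{-2/k}$, we get
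\[
\Sigma_\varpi\ll\|\Omega\|_k^i\big(p^{1/k}\rho^{1/2}\big)^{k-i}\le\|\Omega\|_k^i.
\]
Therefore $\|\Omega\|_k^k\ll(\log p)^{2k}+\sum_{i\le k-2}\|\Omega\|_k^i$, which proves \eqref{schatten}.

For each integer $1\le a\le D$, define a unit vector $v_a$ by $v_a(\infty)=0$ and
\[
v_a(u)=p^{-\half}\sum_{n\le N}\alpha_ne\Big(-\frac{anu}p\Big)\qquad(u\in\F_p).
\]
All the products $an$ lie in $I$. By Parseval's identity and the divisor bound, $\|\sum_az_av_a\|^2\ll p^\epsilon\sum_a|z_a|^2$ for all complex $z_a$. Equivalently, the sum of the projections onto the $v_a$ has operator norm $O(p^\epsilon)$. As $k$ is even, Jensen's inequality and \eqref{schatten} give
\[
\sum_{a\le D}|\langle\Omega v_a,v_a\rangle|^k\le\sum_{a\le D}\langle\Omega^kv_a,v_a\rangle\ll p^\epsilon\Tr\Omega^k\ll p^\epsilon.
\]
So we can fix $a\le D$ with $\langle\Omega v_a,v_a\rangle\ll p^\epsilon D^{-1/k}$.

A direct calculation gives $\langle v_a,e_{t,y}\rangle=p^{-1}\sum_n\alpha_ne(-ant/p)S(an,y;p)$. Since $\mathbf 1_I(an)=1$, it follows that
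\[
\frac1p\sum_{n\le N}\alpha_nS(n,\xi\overline m;p)=\sum_{t\in\F_p}\hat I(t)\langle v_a,e_{t,\xi\overline{am}}\rangle.
\]
Apply the Cauchy--Schwarz inequality, sum over $m\le N$, and extend the range of $am$ to all of $I$. The sum in the lemma is then
\[
\ll\log p\sum_t|\hat I(t)|\sum_{m\in I}|\langle v_a,e_{t,\xi\overline m}\rangle|^2\le\log p\sum_t|\hat I(t)|\big(\langle B_tv_a,v_a\rangle+\rho\big)\ll p^\epsilon(D^{-1/k}+\rho).
\]
Finally, $\rho\le D^{-1/k}$ and $D\gg p^{1-1/j}/N$.
\end{proof}

\begin{corollary}\label{cor:R}
Under \eqref{standing} and either \eqref{condI} or \eqref{condII}, the sum \eqref{R} satisfies $\mathcal R=o(1)$.
\end{corollary}

\begin{proof}
Under \eqref{condI} we have $N\le p^{1-1/j-4j\eta-\gamma}$. The sequences $\alpha_n$ and $\beta_m$ have $\ell^2$-norm $O(p^\epsilon)$. By \eqref{wbasic}, the Cauchy--Schwarz inequality and Lemma \ref{lem:bilinear},
\[
\mathcal R\ll p^{\eta+\epsilon}\big(p^{-4j\eta-\gamma}\big)^{\frac1{4j}}=p^{\epsilon-\frac\gamma{4j}}.
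\]

Under \eqref{condII} we adapt the argument of \cite{khango,kmn}, gluing $\xi$ to $n$ and to the variable of the first mollifier. Put
\[
F(\chi)=M_{\theta_1}(\chi)\sum_{n\le N}\alpha_n\overline\chi(n),\qquad\nu(h)=\E\,F(\chi)\chi(h),\qquad Q(h)=\sum_{m\le p^{\theta_2}}\frac{y_m}{m^\half}S(h,\overline m;p),
\]
where the $y_m$ in $Q$ are the coefficients of $M_{\theta_2}$. Then $\mathcal R=p^{-1}\sum_{h\in\F_p^\times}\nu(h)Q(h)$.

Let $Y=Np^{\theta_1}$, so that $Y\le p^{1-3\eta-\gamma}$. By \eqref{wbasic} and Parseval's identity,
\[
\sum_h|\nu(h)|\ll p^{\eta+\epsilon}Y^\half,\qquad\sum_h|\nu(h)|^2\le p^\eta\,\E|F(\chi)|^2.
\]
In the expansion of $|F(\chi)|^2$, the coefficient of $\chi(r)$ vanishes unless $H(r)\le Y^2$. It is $O(p^\epsilon H(r)^{-1/2})$ by the count that opens the proof of Lemma \ref{lem:lambda}. So $\E|F(\chi)|^2\ll p^\epsilon$ by \eqref{wsum2}, and
\[
\|\nu\|_{4/3}\le\|\nu\|_1^{1/2}\|\nu\|_2^{1/2}\ll p^{\frac{3\eta}4+\epsilon}Y^{\frac14}\le p^{\frac{1-\gamma}4+\epsilon}.
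\]
By \cite[Proposition 3.2]{fgkm}, we have $\sum_h\prod_{i=1}^4S(h,\overline m_i;p)\ll p^{5/2}$ unless the $m_i$ form two equal pairs. In that case Weil's bound gives $O(p^3)$. Hence $\|Q\|_4^4\ll p^{3+\epsilon}+p^{5/2+2\theta_2}\ll p^{3+\epsilon}$. H\"older's inequality now gives $\mathcal R\ll p^{\epsilon-\gamma/4}$.
\end{proof}

\section{Optimization}\label{sect:optimization}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Split each of $\cA$ and $\cB$ into its even and odd characters. Discard any part of relative size less than $1/\log p$; this loses a proportion $O(1/\log p)$ of the pairs. Each remaining pair of parts satisfies \eqref{standing}, provided that $\gamma$ is small enough and $\eta$ is increased by an arbitrarily small amount. The function $\vartheta$ is convex on $(0,\half)$, hence continuous. It therefore suffices to work under \eqref{standing}, with $\gamma$ as small as we please.

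We apply Lemma \ref{lem:prop} according to which term attains the maximum in \eqref{vartheta}. For the first term, take $c_2=0$ and $\theta_1=\theta_2=\half-\eta-2\gamma$. For the other two, use the optimal weights $c_i=\theta_i-3\gamma$, as in \cite{kmn}. These give the proportion
\[
\Big(1+\frac1{\theta_1+\theta_2-6\gamma}\Big)^{-1}-o(1).
\]
The second term can be the largest only if $\eta\le\frac1{12}$. In that case
\[
\theta_1=\frac38-\frac{5\eta}2-2\gamma,\qquad\theta_2=\frac14
\]
satisfy \eqref{thetarange} and \eqref{condII}. If the third term is the largest, then
\[
\theta_1=\theta_2=\half\Big(1-\frac1j-(4j+2)\eta\Big)-2\gamma,
\]
with the maximizing $j$, satisfy \eqref{thetarange} and \eqref{condI}. In all three cases the proportion is at least $\mathcal P(\eta)-10\gamma-o(1)$, as required.

It remains to check \eqref{Pbounds}. The first term of \eqref{vartheta} gives $\mathcal P(\eta)\ge\frac{1-2\eta}{3-2\eta}$. If $\eta\le\frac1{100}$, then $j=\lceil1/(2\sqrt\eta)\rceil$ gives
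\[
\vartheta(\eta)\ge1-4\sqrt\eta-6\eta\ge1-5\sqrt\eta\ge\thalf,
\]
so $\mathcal P(\eta)\ge\half-\frac53\sqrt\eta$. If $\frac1{100}\le\eta\le\frac1{16}$, then $\mathcal P(\eta)\ge\frac7{23}>\half-2\sqrt\eta$, and for larger $\eta$ this bound is trivial. Finally, $j=6$ gives $\vartheta(\eta)\ge\frac56-26\eta>\frac58$ when $\eta\le\frac1{125}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:families}]
Take $\cA=\mathcal F$. We shall find $\cB$ with $|\cB|\ge|\mathcal F|p^{-o(1)}$ such that $|\chi_2\mathcal F\setminus\mathcal F|=o(|\mathcal F|)$ uniformly for $\chi_2\in\cB$. The nonvanishing proportions in $\mathcal F$ and in $\cA\times\cB$ then differ by $o(1)$. Since $3(1-\eta)>2$, the result follows from Theorem \ref{thm:main} and the continuity of $\mathcal P$.

In case (a), let $\cB$ be the subgroup. In case (b), let $\cB=\{\psi^j:0\le j<J/\log p\}$. In case (c), $\mathcal F$ is the set of generators of a cyclic group of some order $n$. Let $R$ be the product of the primes $\ell\mid n$ with $\ell\le y:=\log p/\log\log p$, so that $R=p^{o(1)}$. Let $\cB$ be the set of $R$-th powers in this group. For $\chi_2\in\cB$, the proportion of $\chi_1\in\mathcal F$ for which $\chi_1\chi_2$ is not a generator is at most
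\[
\sum_{\ell\mid n,\ \ell>y}\frac1{\ell-1}\ll\sum_{y<\ell\le\log p}\frac1\ell+\frac{\omega(n)}{\log p}=o(1).
\]
The last assertion follows on taking $\eta$ small, since $\varphi(p-1)=p^{1-o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:translates}]
Let $0<c<\sigma/3$, and suppose that the set $\cA$ of exceptional characters $\chi$ has more than $p^{1-c}$ elements. Then $|\cA|^2|\cB|\ge p^{2+\sigma/3}$, and Theorem \ref{thm:main} applies with $\eta=(1-\sigma+c)/2$. It shows that the mean over $\chi\in\cA$ of the nonvanishing proportion in $\chi\cB$ is at least $\frac{\sigma-c}{2+\sigma-c}-o(1)$. For $c$ small enough, this contradicts the definition of $\cA$.
\end{proof}

\end{document}
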